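\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\inn}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[A saving in the dimension in Roth's theorem]{Roth's theorem with a nearly polynomial saving in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $N\ge3$, every subset of $\{1,\ldots,N\}^d$ without non-trivial three-term arithmetic progressions has density $\ll d^{-c/\log\log d}$. For fixed $N$, no saving better than $d^{-1/2}$ is possible. It follows that the bound of Bloom and Sisask in Roth's theorem holds in every dimension with $\log Nd$ in place of $\log N$. The case $N=3$ is Moser's cube problem.
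\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper strengthens Roth's theorem by obtaining a saving from the dimension. Call a set \emph{progression-free} if it contains no solution to $x+z=2y$ with $x\ne z$, and let $r(N,d)$ be the largest density of a progression-free subset of $\{1,\ldots,N\}^d$.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, uniformly for $N\ge3$ and $d\ge3$,
\[r(N,d)\ll d^{-c/\log\log d}.\]
\end{theorem}

Bloom and Sisask \cite{BS20} proved that $r(N,1)\ll(\log N)^{-1-c}$. Kelley and Meka \cite{KM} improved this to $\exp(-c(\log N)^{1/12})$, and the exponent has since been raised to $1/9$ by Bloom and Sisask \cite{BS23} and to $1/6-o(1)$ by Raghavan \cite{Ra}. As $r(N,d)$ is non-increasing in $d$, these bounds hold in every dimension, but they gain nothing as $d$ grows. We do not improve them when $d=1$.

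The problem of estimating $r(3,d)$ was posed by Moser \cite{Mo}. That $r(3,d)\to0$ follows from the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{FK}. Polymath's proof of that theorem \cite{Po12} gives $(\log^*d)^{-1/2}$. The strongest earlier bound known to us is $(\log\log\log\log d)^{-c}$, due to Bhangale, Khot, Liu, and Minzer \cite{BKLM}. In the other direction, spheres are progression-free, as Behrend \cite{Be} observed, so Chebyshev's inequality gives
\begin{equation}\label{sphere}
r(N,d)\gg N^{-2}d^{-1/2}.
\end{equation}

Theorem~\ref{main} combines with Raghavan's work to give bounds in terms of $Nd$. The first contains the estimate $r(N,d)\ll(\log Nd)^{-1-c}$. The second matches \eqref{sphere} up to a factor $O(\log\log Nd)$ in the exponent.

\begin{corollary}
Let $N\ge3$ and $d\ge1$. Then $r(N,d)\ll\exp(-(\log Nd)^{1/7})$. If $d\ge(\log N)^5$ then
\[r(N,d)\ll(Nd)^{-c/\log\log Nd}.\]
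\end{corollary}
\begin{proof}
When $d\ge N$ both claims follow from Theorem~\ref{main}. When $d<N$ the first follows from Raghavan's bound for $r(N,1)$. For the second we may then assume that $N$ is large and $d=\lfloor(\log N)^5\rfloor$.

We use the iterative proposition of \cite[Section 4]{Ra}. Suppose that a set has density $\alpha$ in a regular Bohr set $B$ of rank $k$ and radius $\rho$, in a cyclic group $G$ of odd order, and put $L=\log(2/\alpha)$. Then either the set contains at least $\frac14\alpha^3|B^1||B^2|$ progressions, where $B^1,B^2$ are dilates of $B$ by factors $\gg k^{-2}$, or for some $\sigma\ge1+2^{-12}$ a translate of it has density at least $\sigma\alpha$ in a regular Bohr set of rank $k+O(L^4)$ and radius at least $(2kL)^{-O(\log\sigma)}\rho$.

Take $G=\prod_{i\le d}\Z/p_i\Z$, with distinct primes $p_i\in[2N,4N]$. A progression-free set of density $\alpha\ge1/N$ in the box remains progression-free in $G$. By averaging, a translate of it has density $\gg\alpha$ in a regular Bohr set of radius $\asymp1/d$ defined by the coordinate characters. Iterate until the first alternative holds. There are at most $|G|$ trivial progressions, and a Bohr set has size at least $(c\rho)^k|G|$. Hence $\log|G|\ll(d+L^5)L\log(2dL)$, which gives $L\gg\log N/\log\log N$.
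\end{proof}

We also obtain a form of Roth's theorem in which the common difference is restricted.

\begin{corollary}
Let $h_1,\ldots,h_d$ be elements of a finite abelian group $G$, where $d\ge3$, and let $A\subset G$ have density at least $Cd^{-c/\log\log d}$. Then $A$ contains $x-h,x,x+h$ for some $x$ and some $h=\sum\epsilon_ih_i$, with $\epsilon_i\in\{-1,0,1\}$ not all zero.
\end{corollary}
\begin{proof}
For some $g\in G$ the set of $u\in\{1,2,3\}^d$ with $g+\sum u_ih_i\in A$ is at least as dense as $A$. Apply Theorem~\ref{main} to it.
\end{proof}

For example, a subset of $\{1,\ldots,N\}$ of density $C(\log N)^{-c/\log\log\log N}$ contains a non-trivial progression whose common difference is a signed sum of distinct powers of ten. Taking $G=\mathbb{F}_p^d$ gives differences in $\{-1,0,1\}^d$. For the related set of differences $\{0,1,2\}^d$, Bhangale, Khot, and Minzer \cite{BKM} require density $(\log\log\log d)^{-c}$.

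The proof owes much to earlier work. The plan of finding a correlation with a character after a random restriction, and then merging coordinates to make the character constant, comes from \cite{BKM,BKLM}. The quantity studied in Section~\ref{sec:inverse} is essentially the swap norm of \cite{BKLM}, and is also the acceptance probability of the product test of Harrow and Montanaro \cite{HM}. Our measure on the cube is a variant of Polymath's equal-slices measure \cite{Po12}. We use an entropy increment as Fox \cite{Fo} does, and obtain dense models by duality, following Gowers \cite{Go} and Reingold, Trevisan, Tulsiani, and Vadhan \cite{RTTV}. The main new ingredients are an inverse theorem with polynomial bounds (Theorem~\ref{inverse}), an inexpensive way to merge coordinates (Lemma~\ref{merge}), and a chain of dense models which makes the cost of each step nearly proportional to its gain (Lemma~\ref{models}).

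Section 2 fixes notation and Section 3 outlines the argument. Sections 4 to 8 prove Theorem~\ref{main}, and Section 9 discusses what remains open.

\section{Basic notation}

The letters $c,C$ denote positive absolute constants which may change from line to line. We write $\Sigma=\{-1,0,1\}$ and $e(\theta)=e^{2\pi i\theta}$. A \emph{character} is a function $x\mapsto e(\omega\cdot x)$ with $\omega\in\mathbb{R}^n$. A function is \emph{$1$-bounded} if its modulus is at most $1$. The measure $\mu_t$ on $\Sigma$ gives mass $1-t$ to $0$ and mass $t/2$ to each of $\pm1$. A \emph{seed} is an auxiliary random variable, independent of everything introduced before it.

A \emph{subcube} of $\Sigma^n$ of dimension $m$ is a map $\iota:\Sigma^m\to\Sigma^n$ of the form $\iota(u)=x_0+\sum u_jh_j$, where $x_0,h_1,\ldots,h_m\in\Sigma^n$ have disjoint supports and the $h_j$ are non-zero. If $A$ is progression-free then so is $\iota^{-1}(A)$.

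\subsection*{Restrictions}
Suppose that $\mu=\rho\nu+(1-\rho)\bar\nu$, where $\mu,\nu,\bar\nu$ are probability measures on $\Sigma$. To sample $x\sim\mu^n$ we can put each coordinate into a set $T$ independently with probability $\rho$, and then draw the coordinates in $T$ from $\nu$ and the others from $\bar\nu$. We call $\xi=(T,x_{T^c})$ a \emph{$(\rho,\nu)$-restriction}. A function $F$ of $x$ induces a function $F_\xi$ of $x_T$, and we set
\[\norm{F}_{\rho,\nu}=\E_\xi\sup_\omega\bigl|\E[F(x)e(\omega\cdot x)\mid\xi]\bigr|.\]
If $\rho'\nu'\le\rho\nu$, then a $(\rho'/\rho,\nu')$-restriction of $x_T$ \emph{refines} $\xi$ to a $(\rho',\nu')$-restriction $\xi'$ of $x$. In this coupling $\xi$ and $x$ are conditionally independent given $\xi'$, and
\begin{equation}\label{mono}
\norm{F}_{\rho',\nu'}=\E_\xi\norm{F_\xi}_{\rho'/\rho,\nu'}\ge\norm{F}_{\rho,\nu}.
\end{equation}

We often use the following standard fact, which says that conditioning on a sparse random set hardly changes an expectation.

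\begin{lemma}\label{weak}
Suppose that the pairs $(W_i,1_{i\in T})$ are independent, and that $\P(i\in T\mid W_i)\le\delta\le1$ for all $i$. Then for every function $\Phi$ of $W=(W_i)$,
\[\E\bigl|\E[\Phi\mid T]-\E\Phi\bigr|^2\le\delta\,\E|\Phi|^2.\]
\end{lemma}
\begin{proof}
Let $T^*$ contain each $i$ with probability $\delta$, independently of $W$. We can generate $T$ by keeping each $i\in T^*$ with probability $\P(i\in T\mid W_i)/\delta$. So the left-hand side is at most the variance of $\E[\Phi\mid T^*,W_{T^*}]$. If $\Phi=\sum_I\Phi_I$ is the Efron--Stein decomposition, this variance is $\sum_{I\ne\emptyset}\delta^{|I|}\norm{\Phi_I}_2^2$.
\end{proof}

\subsection*{Entropy}
We write $D_\cG(Q\|P)$ for the relative entropy of two probability measures restricted to a $\sigma$-algebra $\cG$. Besides Pinsker's inequality we need two consequences of the chain rule: for $E\in\cG$,
\begin{equation}\label{ent}
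Q(E)\le\frac{D_\cG(Q\|P)+1}{\log(1/P(E))}
\quad\text{and}\quad
D_\cG\bigl(Q(\cdot\mid E)\,\|\,P(\cdot\mid E)\bigr)\le\frac{D_\cG(Q\|P)}{Q(E)}.
\end{equation}

\section{Sketch of the proof}

It is enough to treat $A\subset\Sigma^n$. In a progression $x,y,z$ the endpoints have the same support, and the midpoint is obtained from either of them by setting some coordinates to zero. We therefore measure density using $\mu_t^n$ with $t$ random, and look for midpoints with $t$ small and endpoints with $t$ large.

\subsection*{Density increment}
Since $x$ and $z$ have the same support, the density of $A$ given the support matters as well as the density itself. Our potential is the sum of the logarithms of these two quantities, averaged over $A$. An \emph{$R$-observation} reveals all but a proportion $1/R$ of the coordinates, together with the values of $R$ characters. We show that if $A$ is progression-free then some $R$-observation with $R\ge\log n$ raises the potential by $\gg\log R/\log\log n$. We then realise this gain on a subcube of dimension $n/R^{O(1)}$. If $A$ has density $\alpha$, the potential can rise by only $O(\log(2/\alpha))$ in total, so $\log n\ll\log(2/\alpha)\log\log n$.

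\subsection*{Subcubes}
By the pigeonhole principle, any $O(R\log n)$ coordinates support a vector on which $R$ given characters are trivial. We build a subcube from randomly placed vectors of this kind. Each coordinate has exactly the right distribution, and the randomness of the placement hides the correlations between coordinates.

\subsection*{Counting progressions}
Our inverse theorem implies that the dual functions of the progression count are determined, up to an error $1/R$, by $R^{O(1)}$-observations. If no observation has a large gain, we can replace the normalised indicator function of $A$ by a sequence of models with smaller and smaller bounds, without much changing the count. The last model is close to the constant $1$, and so $A$ contains progressions.

\section{Density increments}

Fix $n$ and a power of two $q\ge4$. Let $t$ be uniform on $[\frac14,\frac34)\cap q^{-1}\Z$, let $U_1,\ldots,U_n$ be uniform on $[0,1)$, and let $\sigma_1,\ldots,\sigma_n$ be uniform signs, all independent. Put
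\[S=\{i:U_i<t\}\qquad\text{and}\qquad x_i=\sigma_i1_{i\in S}.\]
Given $t$, the law of $x$ is $\mu_t^n$. We call this \emph{the model}, and denote its probability measure by $\P$.

We identify a non-empty set $A\subset\Sigma^n$ with the event $x\in A$, and write $\beta=\P(A)$ and $\Q=\P(\cdot\mid A)$. Let $\P^*$ be the measure with density $\P(A\mid t,S)/\beta$ with respect to $\P$. The \emph{potential} of $A$ is
\[\Psi(A,q)=\log\beta+\E_\Q\log\P(A\mid t,S).\]
By Jensen's inequality,
\begin{equation}\label{psi}
2\log\beta\le\Psi(A,q)\le\log\beta\le0.
\end{equation}

The letter $R$, with or without subscripts, always denotes a power of two with $4\le R\le q/4$. Divide $[\frac14,\frac34)$ into $R$ equal half-open intervals. Let $I_R$ be the half-open interval of length $1/R$ concentric with the one containing $t$, and put
\[T_R=\{i:U_i\in I_R\},\qquad t_R=R(t-\inf I_R).\]
Let $\cF_R$ be the $\sigma$-algebra generated by $I_R$, $T_R$, and $(U_i,\sigma_i)_{i\notin T_R}$. As $R$ increases the intervals $I_R$ are nested, so the $\cF_R$ increase. Given $\cF_R$, the pair $(t_R,x_{T_R})$ is distributed like $(t,x)$ in the model with parameters $|T_R|$ and $q/R$.

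\begin{definition}[Observations]
An \emph{$R$-observation} is a $\sigma$-algebra $\cO$ generated by $\cF_R$, a seed, and at most $R$ values $e(\omega_j\cdot x)$, where the $\omega_j\in(n^{-2}\Z)^n$ are determined by $\cF_R$ and the seed. Let $\cO^*$ be generated by $\cO$, $t$, and $S$. The \emph{gain} of $\cO$ is
\[\Gamma(\cO)=D_\cO(\Q\|\P)+D_{\cO^*}(\Q\|\P^*).\]
\end{definition}

Unwinding the definitions gives
\begin{equation}\label{gain}
\Psi(A,q)+\Gamma(\cO)=\E_\Q\log\P(A\mid\cO)+\E_\Q\log\P(A\mid\cO^*).
\end{equation}
In the next two propositions, and in their proofs, $n$ is sufficiently large and $q\ge n$.

\begin{proposition}\label{findgain}
There is $c_0\in(0,\frac12)$ with the following property. If $A\subset\Sigma^n$ is progression-free and $\beta\ge n^{-c_0}$, then there is an $R$-observation $\cO$ with $\log n\le R\le n^{1/40}$ and
\[\Gamma(\cO)\ge c_0\frac{\log R}{\log\log n}.\]
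\end{proposition}

\begin{proposition}\label{usegain}
Suppose that $\beta\ge n^{-1/2}$, and that $\cO$ is an $R$-observation with $\log n\le R\le n^{1/40}$ and $\Gamma(\cO)\ge1/\log\log n$. Then there is a subcube $\iota$ of dimension at least $n/R^{13}$ such that
\[\Psi(\iota^{-1}(A),q/R^{10})\ge\Psi(A,q)+\tfrac12\Gamma(\cO).\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\epsilon>0$ be a small constant and let $d$ be large. Suppose that $A\subset\{1,\ldots,N\}^d$ is progression-free and has density $\alpha\ge d^{-\epsilon/\log\log d}$. Fix a power of two $q_0\ge d^2$.

Independently for each coordinate, with probability $\theta=d^{-2/3}$ let it range over $a+\Sigma$ for a uniform $a\in\{2,\ldots,N-1\}$, and otherwise fix it to a uniform value. This gives a random affine copy of some $\Sigma^n$ in the box. Choose a point of this copy according to $\mu_t^n$. For fixed $t$ its $d$ coordinates are independent, and each has a density within $2\theta$ of $1$. Its law is therefore within $((1+4\theta^2)^d-1)^{1/2}\ll d^{-1/6}$ of uniform. By this and Chernoff's inequality, there is a progression-free $A_0\subset\Sigma^{n_0}$ with $\frac12d^{1/3}\le n_0\le d$ and $\P(A_0)\ge\alpha/2$.

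Apply Propositions~\ref{findgain} and \ref{usegain} repeatedly, obtaining sets $A_i\subset\Sigma^{n_i}$ and parameters $q_i$ and $R_i$. By \eqref{psi}, the total increase in the potential is at most $2\log(2/\alpha)$. So at every stage
\[\sum_i\log R_i\le4c_0^{-1}\log(2/\alpha)\log\log d\le\tfrac1{100}\log d.\]
Consequently $d^{1/6}\le n_i\le d\le q_i$. Also $\P(A_i)\ge\alpha^2/4\ge n_i^{-c_0}$, again by \eqref{psi}. The iteration can therefore continue indefinitely, which is impossible since $R_i\ge4$.
\end{proof}

\section{From observations to subcubes}

Because $A$ may be sparse, we need random subcubes which preserve small probabilities up to a small relative error.

\begin{lemma}\label{merge}
Let $L:\Z^m\to G$ be a homomorphism to an abelian group of order less than $2^k$. Let $p\ge2$ and $a\in[\frac14,\frac34]$, and let $\rho>0$ satisfy $\delta:=C\rho pk^2\log(m+2)\le1$. There is a random subcube $\iota$ of $\Sigma^m$, on which $L$ is constant, with the following properties.
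\begin{enumerate}
\item Its dimension $m'$ dominates a binomial variable with at least $m/k-Cpk$ trials and success probability $\rho$.
\item Let $\tau\in[\frac14,\frac34]$, $u\sim\mu_\tau^{m'}$, and $x\sim\mu_{(1-\rho)a+\rho\tau}^m$. Then for all $f:\Sigma^m\to[0,1]$,
\[|\E f(\iota(u))-\E f(x)|\le\delta\bigl(\E f(x)+e^{-p}\bigr).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m_0=C_0pk^2$, with $C_0$ a large constant. While more than $m_0$ coordinates are unused, choose a uniformly random set $K$ of $k$ of them. Two elements of $\{0,1\}^K$ have the same image under $L$, so there is a non-zero $h\in\Sigma^K$ with $L(h)=0$. With probability $\rho$ make $h$ one of the generators of $\iota$. Otherwise fix the coordinates in its support independently according to $\mu_a$. In either case the support of $h$ is now used. At the end, fix the unused coordinates according to $\mu_a$. Clearly $L$ is constant on $\iota$, and (1) holds.

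Put $\mu=(1-\rho)\mu_a+\rho\mu_\tau$, whose atoms are all at least $1/8$. Suppose that $l>m_0$ coordinates are unused. Perform one step, giving $h$ a coefficient drawn from $\mu_\tau$ if it is a generator, and draw the coordinates which are still unused from $\mu$. Let $D$ be the density of the resulting point of $\Sigma^l$ with respect to $\mu^l$.

Choose a real orthonormal basis of $L^2(\mu)$ containing $1$. Its elements are bounded by $3$. Expand $D$ in the product basis. Every coordinate has law exactly $\mu$, so the coefficients of degree one vanish. Given $K$ and $h$, a basis function of degree $j\ge2$ has mean zero unless its $j$ coordinates lie in $K$, and its mean always has modulus at most $\rho3^j+(3\rho)^j$. Its coefficient in $D$ is thus at most $2\rho(3k/l)^j$ in modulus. There are at most $(2l)^j$ such functions. The hypercontractive inequality \cite[Theorem 10.21]{OD} gives $\norm{g}_p\le(8p)^{j/2}\norm{g}_2$ for $g$ of degree $j$, so
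\[\norm{D-1}_p\le2\rho\sum_{j\ge2}(144pk^2/l)^{j/2}\ll\rho pk^2/l.\]
By H\"older's inequality, every $g:\Sigma^l\to[0,1]$ satisfies
\[|\E(D-1)g|\le\norm{D-1}_p(\E g)^{1-1/p}\ll\frac{\rho pk^2}{l}(\E g+e^{-p}).\]

Let $P_l$ be the expectation of $f+e^{-p}$ when we run the construction until at most $l$ coordinates are unused, give the generators independent coefficients from $\mu_\tau$, and draw the unused coordinates from $\mu$. The experiments defining $P_l$ and $P_{l-1}$ differ only by a single step, taken if exactly $l$ coordinates are unused. Conditioning on the earlier steps gives $P_{l-1}=(1+O(\rho pk^2/l))P_l$ for $l>m_0$. Replacing $\mu$ by $\mu_a$ on the last coordinates costs a further factor $1+O(\rho m_0)$. Since $P_m=\E f(x)+e^{-p}$, multiplying these estimates proves (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{usegain}]
Put $\rho=R^{-9}$ and $\tau=t_{R^{10}}$. Then $t_R=(1-\rho)a+\rho\tau$, where $a\in[\frac14,\frac34]$ is determined by $I_{R^{10}}$. Given $\cF_R$ and the seed, the characters of $\cO$ are determined by a homomorphism $\Z^{T_R}\to(\Z/n^2\Z)^R$. Apply Lemma~\ref{merge} to it with $k=\lceil3R\log n\rceil$ and $p=\log n$, so that $\delta\le(\log n)^{-2}$. Together with $x_{T_R^c}$, this gives a random subcube $\iota$ of $\Sigma^n$. By Chernoff's inequality its dimension is at least $n/R^{13}$, except with probability at most $e^{-\sqrt n}$.

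Let $\tilde\P$ describe the experiment in which $x$ is replaced by $\iota(u)$, the coordinates of $u$ being drawn from $\mu_\tau$. Let $\mathcal C$ be generated by $\cF_R$, the seed, $a$, and $\iota$. Let $\mathcal C^*$ also include $\tau$ and the support of $u$. Then $\cO\subset\mathcal C$ and $\cO^*\subset\mathcal C^*$. Given $\mathcal C$, the pair $(\tau,u)$ follows the model with parameter $q/R^{10}$. So, writing $\beta'$ and $\Psi'$ for the probability and potential of $\iota^{-1}(A)$ in that model, with $\beta'\Psi'=0$ if $\beta'=0$,
\[\tilde\E\,\beta'\Psi'=\tilde\E\,1_A\log\tilde\P(A\mid\mathcal C)+\tilde\E\,1_A\log\tilde\P(A\mid\mathcal C^*).\]

Let $g=\max(\P(A\mid\cO),1/n)$. Since $v\log v\ge v\log g+v-g$ for $v\ge0$, the first term is at least $\tilde\E(1_A\log g+1_A-g)$. The functions $1_A\log(1/g)/\log n$, $1_A$, and $g$ take values in $[0,1]$ and have $\P$-mean $O(\beta)$. Applying Lemma~\ref{merge} to each, conditionally on $\cF_R$, the seed, and $t$, shows that the first term is at least
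\[\E\,1_A\log\P(A\mid\cO)-O(\beta/\log n).\]
The same argument with $\cO^*$ handles the second term. Write $\Psi=\Psi(A,q)$ and $\Gamma=\Gamma(\cO)$. By \eqref{gain}, $\tilde\E\beta'\Psi'\ge\beta(\Psi+\Gamma)-O(\beta/\log n)$. Also $\tilde\E\beta'=(1+O(\log^{-2}n))\beta$ and $\Gamma\le|\Psi|\le\log n$. Therefore
\[\tilde\E\,\beta'(\Psi'-\Psi-\tfrac12\Gamma)\ge\tfrac14\beta\Gamma.\]
Subcubes of small dimension contribute at most $e^{-\sqrt n}\log n$ to the left-hand side, and the result follows.
\end{proof}

\section{An inverse theorem}\label{sec:inverse}

Write $L^2(\{\pm1\}^n)=\bigotimes_iH_i$, with the uniform probability measure. On functions of a pair $(x,z)$, let $W_i$ exchange $x_i$ and $z_i$, and let $\Pi_i=\frac12(1+W_i)$. For a set $B$ of coordinates put $W_B=\prod_{i\in B}W_i$ and $\Pi_B=\prod_{i\in B}\Pi_i$. The product $\Pi$ of all the $\Pi_i$ is the orthogonal projection onto functions of $x+z$.

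Let $\Theta_B^X$ be the partial trace of $XX^*$ over the coordinates outside $B$. This is the positive operator on $\bigotimes_{i\in B}H_i$ with
\[\inn{\Theta_B^X\chi,\chi}=\E_{x_{B^c}}|\E_{x_B}X\bar\chi|^2.\]
We extend it by the identity on the other factors. Expanding both sides shows that, for all functions $u,v$,
\begin{equation}\label{swap}
\inn{W_B(u\otimes X),v\otimes X}=\inn{\Theta^X_Bu,v}.
\end{equation}

\begin{theorem}\label{inverse}
Let $0<\eta\le\frac12$ and let $X$ be a $1$-bounded function on $\{\pm1\}^n$. If $\norm{\Pi(X\otimes X)}_2^2\ge\eta$, then $\norm{X}_{\theta,\mu_1}\ge\theta$ for $\theta=\eta^C$.
\end{theorem}

The proof is a form of dependent random choice. Contracting $X$ against random vectors in some coordinates makes it nearly a product on a sparse set of the others.

\begin{proof}
All unmarked norms are Hilbert space norms. Let $b=\eta^2/16$. Independently put each coordinate in $B$ with probability $b$, in $J$ with probability $\frac14$, and otherwise in neither. For $i\in J$ take independent isotropic complex Gaussian vectors $g_i\in H_i$, scaled so that $\E(g_ig_i^*)^{\otimes2}=\Pi_i$. Let
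\[X_g=\Bigl(\bigotimes_{i\in J}g_i^*\Bigr)X\in\bigotimes_{i\notin J}H_i.\]
For any operator $K$ acting only on coordinates outside $J$,
\begin{equation}\label{gauss}
\E_g\inn{KX_g^{\otimes2},X_g^{\otimes2}}=\inn{K\Pi_JX^{\otimes2},X^{\otimes2}}.
\end{equation}
In particular $\E_g\norm{X_g}^4\le1$.

\emph{Step 1: $X_g$ is nearly a product on $B$.} For $i\in B$, let $\lambda_i\ge\lambda_i'$ be the two eigenvalues of $\Theta^{X_g}_{\{i\}}$ on $H_i$, and let $\chi_i$ be a unit eigenvector for $\lambda_i$. Then $\lambda_i+\lambda_i'=\norm{X_g}^2$ and, by \eqref{swap},
\[\norm{(1-\Pi_i)X_g^{\otimes2}}^2=\lambda_i\lambda_i'\ge\tfrac12\norm{X_g}^2\lambda_i'.\]
Let $P$ project the factors in $B$ onto $\bigotimes_{i\in B}\chi_i$, so that $\norm{(1-P)X_g}^2\le\sum_{i\in B}\lambda_i'$. The $\Pi_i$ are commuting projections. On a joint eigenspace where exactly $k$ of them vanish, $\E_{B,J}\sum_{i\in B}(1-\Pi_i)\Pi_J$ acts as the scalar $bk(3/4)^{k-1}\le2b$. Hence \eqref{gauss} gives
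\begin{equation}\label{step1}
\E\norm{X_g}^2\norm{(1-P)X_g}^2\le4b.
\end{equation}

\emph{Step 2: $X_g$ correlates with $X$ on $B$.} We use three copies of the space, with superscripts showing which copies are exchanged. By \eqref{gauss} and \eqref{swap},
\[\E\norm{X_g}^2\inn{\Theta_B^XX_g,X_g}=\E_{B,J}\inn{W_B^{13}\Pi_J^{12}X^{\otimes3},X^{\otimes3}}=\inn{M^{\otimes n}X^{\otimes3},X^{\otimes3}},\]
where $M=\frac14\Pi^{12}+bW^{13}+(\frac34-b)$ acts on the three copies of a single coordinate. Compare $M$ with $M_0=\Pi^{12}\Pi^{13}$. Both are the identity on fully symmetric tensors, and both preserve the orthogonal complement. On that complement $M$ is self-adjoint with $M\ge\frac34-2b\ge\frac12$, while $M_0$ has norm at most $\frac12$. Indeed, $M_0$ vanishes in the sign representation of $S_3$, and in the two-dimensional representation it is the product of projections onto two lines at angle $\pi/3$. Thus $M^{-1/2}M_0M^{-1/2}$ is a contraction, and so are its tensor powers. It follows that
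\[\inn{M^{\otimes n}X^{\otimes3},X^{\otimes3}}\ge|\inn{M_0^{\otimes n}X^{\otimes3},X^{\otimes3}}|=\norm{\psi}^2,\]
where $\psi(x)=\E_z\Pi(X\otimes X)(x,z)\overline{X(z)}$. Since $\inn{\psi,X}\ge\eta$, we obtain
\begin{equation}\label{step2}
\E\norm{X_g}^2\inn{\Theta_B^XX_g,X_g}\ge\eta^2.
\end{equation}

Let $m_B$ be the maximum of $\inn{\Theta_B^X\chi,\chi}$ over products $\chi=\bigotimes_{i\in B}\chi_i$ of unit vectors. As $0\le\Theta_B^X\le1$,
\[\inn{\Theta_B^XX_g,X_g}\le2m_B\norm{X_g}^2+2\norm{(1-P)X_g}^2.\]
By \eqref{step1} and \eqref{step2}, $\eta^2\le2\E m_B+8b$, so $\E m_B\ge\eta^2/4$.

\emph{Step 3: from products to characters.} Let $\xi$ be a $(b,\mu_1)$-restriction and put $\delta=\eta/3$. By the last estimate, with probability at least $\eta^2/8$ there is a product $\chi$ of unit vectors with $|\inn{X_\xi,\chi}|\ge\delta$. Fix such $\xi$ and $\chi$. Up to a unimodular constant, $\chi=|\chi|e(\omega\cdot x)$ for some $\omega$. Since $X$ is $1$-bounded, $\prod_i\E|\chi_i|\ge\delta$. For a further $(\delta^3/8,\mu_1)$-restriction $\xi'$ with free set $T$,
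\[\E\bigl||\chi|-\E[|\chi|\mid\xi']\bigr|^2=\E\Bigl(1-\prod_{i\in T}(\E|\chi_i|)^2\Bigr)\le\frac{\delta^3}{4}\log\frac1\delta\le\frac{\delta^2}4.\]
So $\E[X_\xi e(-\omega\cdot x)\mid\xi']$ has $L^2$ norm at least $\delta/2$. Being $1$-bounded, it has $L^1$ norm at least $\delta^2/4$. The theorem now follows from \eqref{mono}.
\end{proof}

For $X$ on $\{\pm1\}^n$ define
\[\norm{X}_{\mathrm{end}}=\sup|\E X(x)F(\tfrac{x+z}2)Y(z)|.\]
The supremum is over $1$-bounded $F,Y$ and $r\in[\frac12,\frac34]$. Here $x$ is uniform and, independently for each $i$, $z_i=x_i$ with probability $r$ and $z_i=-x_i$ otherwise.

\begin{corollary}\label{end}
Let $0<\eta\le\frac12$. If $X$ is $1$-bounded and $\norm{X}_{\mathrm{end}}\ge\eta$, then $\norm{X}_{\rho,\mu_1}\ge\eta^C$ for every $\rho\le\eta^C$.
\end{corollary}
\begin{proof}
The law of $(x_i,z_i)$ is an equal mixture of the uniform law and another law. Condition on the set of coordinates drawn from the uniform law, and on $(x,z)$ outside it. On $x$ this induces a $(\frac12,\mu_1)$-restriction. With probability at least $\eta/2$ the restricted functions $X',Y'$ satisfy $\norm{\Pi(X'\otimes Y')}_2\ge\eta/2$. Since $\Pi$ is the average of $W_B$ over all $B$, \eqref{swap} and the Cauchy--Schwarz inequality give
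\[\norm{\Pi(X'\otimes Y')}_2^2=\E_B\operatorname{tr}(\Theta_B^{X'}\Theta_B^{Y'})\le\norm{\Pi(X'\otimes X')}_2\norm{\Pi(Y'\otimes Y')}_2,\]
with the trace taken on $\bigotimes_{i\in B}H_i$. Apply Theorem~\ref{inverse} to $X'$, and then \eqref{mono}.
\end{proof}

Duality turns such inverse theorems into decompositions.

\begin{lemma}\label{decomp}
Let $\norm{\cdot}_*$ be a seminorm on $L^1(\mu^n)$ with $\norm{\cdot}_*\le\norm{\cdot}_1$. Suppose that every $1$-bounded $g$ with $\norm{g}_*\ge\eta^2$ has $\norm{g}_{\rho,\nu}\ge1/M$. Then for every $1$-bounded $F$ there is a function
\[F^\sharp(x)=\E[a\,e(\omega\cdot x)\mid x]\qquad\text{with}\qquad\norm{F-F^\sharp}_*\le\eta,\]
where $a$ and $\omega$ are determined by a $(\rho,\nu)$-restriction and a seed, and $|a|\le M$.
\end{lemma}
\begin{proof}
The possible $F^\sharp$ form a compact convex set. If the conclusion fails, the minimax theorem gives $g$ such that $|\inn{\cdot,g}|\le\norm{\cdot}_*$ and $\Re\inn{F-F^\sharp,g}>\eta$ for all $F^\sharp$. Thus $g$ is $1$-bounded and
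\[\Re\inn{F,g}\ge\eta+M\norm{g}_{\rho,\nu}.\]
In particular $\norm{g}_*\ge\norm{g}_2^2\ge\eta^2$. The right-hand side therefore exceeds $1$, which is impossible.
\end{proof}

\section{Structure of dual functions}

We return to the model, with $n$ large and $q\ge n$. The delicate point in this section is that the characters of an observation may not depend on the exact value of $t$, or on the part of $S$ which has not been revealed.

\begin{definition}[Simple functions]
A function of $(t,x)$ is \emph{$R$-simple} if it equals $\E[a\,e(\omega\cdot x)\mid t,x]$, where $a$ and $\omega$ are determined by $\cF_R$ and a seed, and $|a|\le R$. It is \emph{weakly $R$-simple} if $a$, but not $\omega$, may also depend on $(t,S)$.
\end{definition}

Both classes are closed under averaging and increase with $R$.

\begin{lemma}\label{sample}
Let $8\le R\le n^{1/8}$. If $\psi$ is $R$-simple, there are an $R^7$-observation $\cO$ and an $\cO$-measurable $\psi'$ such that $\E[|\psi-\psi'|\mid t,x]\le1/R$ for all $(t,x)$. The same holds for weakly $R$-simple $\psi$, with $\psi'$ now $\cO^*$-measurable.
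\end{lemma}
\begin{proof}
Write $T=T_{R^7}$. Let $W_i=(U_i,\sigma_i)$ if $i\notin T_R$, and let $W_i$ be a dummy symbol otherwise. Given $(t,x)$, the pairs $(W_i,1_{i\in T})$ are independent and $\P(i\in T\mid W_i)\le4R^{-6}$. By Lemma~\ref{weak}, replacing $\psi$ by $\E[a\,e(\omega\cdot x)\mid t,x,T]$ costs at most $2R^{-2}$ in conditional mean.

The law of $W$ given $(t,x,T)$ is determined by $\cF_{R^7}$. Indeed, for $i\notin T$ the variable $U_i$ is uniform on the part of $[0,1)$ to the left or to the right of $I_{R^7}$, according as $x_i\ne0$ or $x_i=0$. Using $\cF_{R^7}$ and a new seed, we can therefore draw $R^6$ independent copies of $W$ and the old seed from this conditional law. Let $\psi'$ be the average of the resulting values $a\,e(\omega\cdot x)$, with each $\omega$ rounded to $(n^{-2}\Z)^n$. Sampling costs at most $R^{-2}$, and rounding at most $\pi R/n$.
\end{proof}

From now on $s$ denotes an element of $[\frac14,\frac38)\cap q^{-1}\Z$. For functions on $\Sigma^n$ put
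\[\Lambda_s(X,F,Y)=\E X(x)F(y)Y(z).\]
Here $x\sim\mu_{1/2}^n$, the point $y$ is obtained by keeping each coordinate of $x$ with probability $2s$ and otherwise setting it to zero, and $z=2y-x$. In the rest of this section $n^{-c}\le\eta\le\frac12$, with $c$ small.

\begin{lemma}\label{middle}
There is $R\le\eta^{-C}$, depending only on $\eta$, with the following property. For all $1$-bounded $X,Y$ there is an $R$-simple $\psi$ such that, for all $s$ and all $1$-bounded $F$,
\[\bigl|\Lambda_s(X,F,Y)-\E_{y\sim\mu_s^n}F(y)\psi(s,y)\bigr|\le\eta.\]
\end{lemma}
\begin{proof}
In this proof we call the variables of the model $(s,y)$ instead of $(t,x)$, and work on the event $s<\frac38$. Put $V=\{i:U_i<\frac12\}$, $x_i=\sigma_i1_{i\in V}$, and $z=2y-x$. Given $s$, this is the triple defining $\Lambda_s$. For every $R$ we have $I_R\subset[0,\frac12)$, so $\cF_R$ determines $V$, and determines $x$ and $z$ outside $T_R$.

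For each $V$ apply Lemma~\ref{decomp} and Corollary~\ref{end} to the restriction of $X$ to $\{\pm1\}^V$. We may take $M\le\eta^{-C}$, and $\rho=2/R_1$ for any $R_1\ge\eta^{-C}$. Given $(s,x)$, the set $T_{R_1}$ contains each element of $V$ independently with probability $2/R_1$. So we obtain $a$ and $\omega$, determined by $\cF_{R_1}$ and a seed, such that $|a|\le M$ and replacing $X(x)$ by $\E[a\,e(\omega\cdot x)\mid s,x]$ changes $\Lambda_s(X,F,Y)$ by at most $\eta/3$.

Given $(s,x)$ we have $\P(i\in T_{R_1}\mid y_i)\le8/R_1$. By Lemma~\ref{weak}, the conditional covariance of $F(y)Y(z)$ and $a\,e(\omega\cdot x)$ has modulus at most $M\sqrt{8/R_1}$. Choose $R_1$ to make this at most $\eta/3$. Since $x=2y-z$, it follows that $\Lambda_s(X,F,Y)$ is within $2\eta/3$ of
\[\E[F(y)\,aZe(2\omega\cdot y)\mid s],\qquad Z=\E[e(-\omega\cdot z)Y(z)\mid\cF_{R_1},\text{seed},s,y].\]

Fix $\cF_{R_1}$ and the seed, and expand $e(-\omega\cdot z)Y(z)=\sum_{I\subset T_{R_1}}b_I\prod_{i\in I}z_i$, where $\sum|b_I|^2\le1$. Then $Z=\sum_Ib_I\prod_{i\in I}y_i$. For $R\ge R_1$, let $Z'$ be the same polynomial with the variables in $T_R$ set to zero. It is $1$-bounded, and determined by $\cF_R$ and the seed. Orthogonality in the signs gives
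\[\E[|Z-Z'|^2\mid s]\le\max_{k\ge1}\,k\frac{R_1}{R}\Bigl(\frac34\Bigr)^{k-1}\le\frac{2R_1}R.\]
Choose $R\ge M$ with $M\sqrt{2R_1/R}\le\eta/3$, and take $\psi=\E[aZ'e(2\omega\cdot y)\mid s,y]$.
\end{proof}

\subsection*{The count of progressions}
Let $\P^-=\P(\cdot\mid t<\frac38)$. Let $\P^+$ be any probability measure whose density with respect to $\P$ is a function of $(t,S)$ supported on $t\ge\frac58$. Write $\E^\pm$ for the corresponding expectations.

Draw $(t,x)$ from $\P^+$, and draw $s$ uniformly and independently. Let $V$ contain each element of $S$ independently with probability $1/(2t)$. For each $i\in V$ put $y_i=x_i$ with probability $2s$, set all other coordinates of $y$ to zero, and let $z=2y-x$. Let $\gamma$ be the density of the law of $V$ with respect to the uniform measure on subsets of $\{1,\ldots,n\}$, and put $\kappa=\min(1,1/\gamma)$. Define
\[\Lambda(X,F,Y)=\E\,\kappa(V)X(t,x)F(s,y)Y(t,z).\]
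This is symmetric in $X$ and $Y$.

Given $V$, the signs $x_V$ are uniform and independent of $(t,x_{V^c})$, and $z=-x$ outside $V$. We can sample $(t,x_{V^c})$ from $V$ and a seed, and absorb the factor $\kappa\gamma\le1$ into $X$. Hence for $1$-bounded $X,Y$ there are random $1$-bounded $X',Y'$, not depending on $s$ or $F$, such that
\begin{equation}\label{reduce}
\Lambda(X,F,Y)=\E_{X',Y'}\E_s\,\Lambda_s(X',F(s,\cdot),Y').
\end{equation}

Let $\mathcal D^-$ be the convex hull of the functions $\phi$ defined by $\E^-F\phi=\Lambda(X,F,Y)$ for all $F$, where $X,Y$ are real and $1$-bounded. Let $\mathcal D^+$ be the convex hull of the functions
\[\phi(t,x)=\E[\kappa(V)F(s,y)Y(t,z)\mid t,x],\]
where $F,Y$ are real and $1$-bounded. These are the \emph{dual functions}. For an observation $\cO$, write $\cO^-=\cO$ and $\cO^+=\cO^*$.

\begin{proposition}\label{dual}
For each $\phi\in\mathcal D^\pm$ there are an $R$-observation $\cO$ with $R\le\eta^{-C}$, an event $E\in\cO$, and an $\cO^\pm$-measurable $\phi'$ such that
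\[\P(E)\le\eta\qquad\text{and}\qquad\E^\pm|\phi-\phi'|1_{E^c}\le\eta.\]
\end{proposition}
\begin{proof}
It suffices to obtain $O(\eta)$ in both bounds. For $\mathcal D^-$ the result follows, with $E$ empty, from \eqref{reduce} and Lemmas~\ref{middle} and \ref{sample}.

Let $\phi\in\mathcal D^+$. The parameters $M,R_0,R_1,R_2$ below depend only on $\eta$ and are at most $\eta^{-C}$. We shall find a weakly $R_2$-simple $\psi$ and a non-negative $R_2$-simple $\psi_0$, with $R_2\ge\eta^{-2}$, such that
\begin{equation}\label{goal}
\E\psi_0\le\eta^2\qquad\text{and}\qquad\E^+\max(|\phi-\psi|-\psi_0,0)\le2\eta.
\end{equation}
Lemma~\ref{sample} then gives approximations $\psi'$ and $\psi_0'$. We combine the two observations, and take $\phi'=\psi'$ and $E=\{|\psi_0'|>\eta\}$. Since \eqref{goal} is preserved by averaging, we may assume that $\phi$ comes from a single pair $F,Y$.

\emph{Step 1: decomposing $F$.} Fix $s$ and consider the seminorm $\sup|\Lambda_s(X',\cdot,Y')|$, the supremum being over $1$-bounded $X',Y'$. Take $R_0$ from Lemma~\ref{middle} with accuracy $\eta^2/2$. When the parameter of the model equals $s$, the data in $\cF_{R_0}$ can be generated from a seed and a $(1/R_0,\nu)$-restriction $\xi$, where $\nu=\mu_{s_{R_0}}$ has all atoms at least $\frac18$. So the hypothesis of Lemma~\ref{decomp} holds with $M=2R_0/\eta^2$. We obtain
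\[F^\sharp(s,y)=\E[a\,e(\omega\cdot y)\mid s,y],\qquad|a|\le M,\]
with $a$ and $\omega$ determined by $s$, $\xi$, and a seed. By \eqref{reduce}, replacing $F$ by $F^\sharp$ changes $\phi$ by at most $\eta$ in $L^1(\P^+)$.

\emph{Step 2: moving the restriction.} Treat $s$ as part of the seed and work on the event $t\ge\frac58$. Write $I_{R_1}=[u,u+\rho)$, so that $u>\frac12$ and $t\ge u+\rho/4$. Realise $V$ and $y$ in the model by declaring that
\begin{align*}
i\in V&\iff U_i\in[0,\tfrac12-\tfrac\rho5)\cup[u,u+\tfrac\rho5),\\
y_i\ne0&\iff U_i\in[0,s-\tfrac\rho{10})\cup[u,u+\tfrac\rho{10}),
\end{align*}
with $y_i=\sigma_i$ in the latter case. These are nested subsets of $[0,t)$ of measures $\frac12$ and $s$, so $(V,y)$ has the correct law given $(s,t,x)$.

Under $\P$, and given $s$ and $t$, the pair $\xi'=(T_{R_1},y_{T_{R_1}^c})$ is a $(\rho,\mu_{1/10})$-restriction of $y\sim\mu_s^n$. Couple it as a refinement of $\xi$, and let $F^\flat=\E[a\,e(\omega\cdot y)\mid s,y,\xi']$. Lemma~\ref{weak}, applied given $(s,y)$, shows that $\Delta=|F^\sharp-F^\flat|$ has $\P$-mean at most $M\sqrt{8R_0/R_1}$. Choose $R_1$ to make this at most $\eta^2$.

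Since $\inf I_{8R_1}\ge u+7\rho/32$, the function $\Delta$ is determined by $s$ and $\cF_{8R_1}$. So $\psi_0=\E[\Delta\mid t,x]$, extended by zero to $t<\frac58$, is $R_2$-simple whenever $R_2\ge8R_1+2M$. It satisfies the first bound in \eqref{goal}.

As $\xi$ can be generated from $s$, $\xi'$, and a seed, we may now regard $a$ and $\omega$ as determined by $\cF_{R_1}$ and a seed. We have shown that, up to an error of $L^1(\P^+)$ norm at most $\eta$ and a pointwise error at most $\psi_0$, the function $\phi$ equals
\begin{equation}\label{almost}
\E[aZe(\tfrac12\omega\cdot x)\mid t,x],
\end{equation}
where
\[Z=\E[\kappa(V)e(\tfrac12\omega\cdot z)Y(t,z)\mid\cF_{R_1},\text{seed},t,x].\]

\emph{Step 3: removing the unrevealed signs from $Z$.} Condition on $\cF_{R_1}$, the seed, $t$, and $x$. The pairs $W_i=(1_{i\in V},z_i)$ for $i\in T_{R_1}$ are independent. If such an $i$ lies in $V$ then $z_i$ is a uniform sign, whatever the value of $x_i$. Couple a copy $T$ of $T_{R_2}$ with $W$, coordinate by coordinate, so that $T\cap S\subset V$ and $T$ is independent of $z$ given $V$. This can be done with $\P(i\in T\mid W_i)\le4R_1/R_2$.

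Let $Z'(T)$ be the expectation defining $Z$, conditioned further on $T$ in this coupling. It does not depend on the signs of $x$ in $T$. Thus $Z'(T_{R_2})$ is determined by $\cF_{R_2}$, the seed, $t$, and $S$. By Lemma~\ref{weak}, replacing $Z$ by $Z'(T_{R_2})$ changes \eqref{almost} pointwise by at most $2M\sqrt{R_1/R_2}$. Choose $R_2$ to make this at most $\eta$. The resulting function $\psi$ is weakly $R_2$-simple, and \eqref{goal} follows.
\end{proof}

\section{Concluding the proof}

It remains to prove Proposition~\ref{findgain}. Let $\epsilon>0$ be a small absolute constant. Suppose that $\beta\ge n^{-\epsilon}$, and that every $R$-observation with $\log n\le R\le n^{1/40}$ satisfies
\begin{equation}\label{nogain}
\Gamma(\cO)\le\epsilon\frac{\log R}{\log\log n}.
\end{equation}
We shall find a non-trivial progression in $A$.

Let $R_0$ be the power of two in $[\log n,2\log n)$, and put $R_j=R_0^{2^j}$ and $K_j=R_j^{1/20}$. Let $J\ge0$ be minimal with $K_{J+1}\ge\beta^{-2}$. Then $J\ll\log\log n$ and $R_J\le\max(R_0,\beta^{-40})$.

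By \eqref{nogain} and Pinsker's inequality, $\P$ and $\Q$ are within $O(\sqrt\epsilon)$ on $\cF_{R_0}$. In particular the events $t<\frac38$ and $t\ge\frac58$ each have $\Q$-probability at least $\frac15$. Let $\Q^-$ and $\Q^+$ be $\Q$ conditioned on these events, and define $\Lambda$ using $\P^+=\P^*(\cdot\mid t\ge\frac58)$.

The pair $(t,S)$ has the same law under $\P^+$ and $\Q^+$. So $V$ is distributed as $\{i:U_i<\frac12\}$ is under $\Q^+$. This set is determined by $\cF_{R_0}$ when $t\ge\frac58$, and it is uniform under $\P(\cdot\mid t\ge\frac58)$. Therefore
\begin{equation}\label{kappa}
\Lambda(1,1,1)=\E\kappa(V)\ge1-O(\sqrt\epsilon).
\end{equation}

\begin{lemma}\label{models}
For each sign there are functions $f_0^\pm,\ldots,f_{J+1}^\pm$ of $(t,x)$ such that
\begin{enumerate}
\item $0\le f_j^\pm\le K_j$, the function $f_{J+1}^\pm$ vanishes when $x\notin A$, and $\E^\pm|f_0^\pm-1|\le C\sqrt\epsilon$;
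\item $|\E^\pm(f_j^\pm-f_{j+1}^\pm)\phi|\le R_j^{-1/2}$ for all $\phi\in\mathcal D^\pm$ and $0\le j\le J$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tuples satisfying (1) form a compact convex set, and $\mathcal D^\pm$ is compact, convex, and symmetric. By the minimax theorem it suffices, given $\phi_0,\ldots,\phi_J\in\mathcal D^\pm$, to find a tuple satisfying (1) with
\begin{equation}\label{minimax}
\sum_{j=0}^JR_j^{1/2}\,\E^\pm(f_j-f_{j+1})\phi_j\le1.
\end{equation}

Apply Proposition~\ref{dual} to $\phi_j$ with $\eta=1/R_j$, obtaining $\phi_j'$ and $E_j$. Combining each observation with the earlier ones, we may assume that the observations $\cO_j$ increase with $j$, and that $\cO_j$ is an $R_j^C$-observation. As $\epsilon$ is small, \eqref{nogain} applies to all of them. Put $\cG_j=\cO_j^\pm$ for $j\le J$, and let $\cG_{J+1}$ be the full $\sigma$-algebra. Let $g=d\Q^\pm/d\P^\pm$ and $g_j=\E^\pm[g\mid\cG_j]$. By \eqref{nogain} and \eqref{ent}, for $j\le J$,
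\begin{equation}\label{small}
D_{\cG_j}(\Q^\pm\|\P^\pm)+D_{\cO_j}(\Q\|\P)\ll\epsilon\frac{\log R_j}{\log\log n}.
\end{equation}

Let $\Omega$ be the event that $g_j\le K_j$ for all $j\le J+1$ and no $E_j$ occurs. We have $\P^\pm(g_j>K_j)\le1/K_j$ and $\P(E_j)\le1/R_j$. So \eqref{ent} and \eqref{small} give, for $j\le J$,
\[\Q^\pm(g_j>K_j)+\Q^\pm(E_j)\ll\frac{\epsilon}{\log\log n}+\frac1{\log R_j}.\]
For $j=J+1$, note that $g$ is $1_A/\P^-(A)$ or $1_A/\P(A\mid t,S)$, according to the sign. In both cases $\Q^\pm(g>K_{J+1})\ll1/(\beta K_{J+1})\le K_{J+1}^{-1/2}$. Summing, and taking $n$ large, we find that $\Q^\pm(\Omega^c)\ll\epsilon$.

Now put
\[h_j=\E^\pm[g1_\Omega\mid\cG_j]\qquad\text{and}\qquad f_j=\E^\pm[h_j\mid t,x],\]
with $f_j=0$ off the support of $\P^\pm$. We have $0\le h_j\le g_j$, and $h_j=0$ where $g_j>K_j$. By \eqref{small} and Pinsker's inequality,
\[\E^\pm|h_0-1|\le\E^\pm|g_0-1|+\Q^\pm(\Omega^c)\ll\sqrt\epsilon.\]
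As $h_{J+1}=g1_\Omega$ vanishes off $A$, this proves (1).

Finally, $h_j-h_{j+1}$ is orthogonal to every $\cG_j$-measurable function, is bounded by $K_{j+1}$, and vanishes on $E_j$. Hence
\[|\E^\pm(f_j-f_{j+1})\phi_j|=|\E^\pm(h_j-h_{j+1})(\phi_j-\phi_j')|\le K_{j+1}/R_j=R_j^{-9/10},\]
which implies \eqref{minimax}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{findgain}]
Let $\lambda_j=\Lambda(f_j^+,f_j^-,f_j^+)$. Changing one function at a time and using Lemma~\ref{models},
\[|\lambda_j-\lambda_{j+1}|\le3K_{j+1}^2R_j^{-1/2}=3R_j^{-3/10}.\]
For $u,v,w\ge0$ we have $uvw\ge1-|1-u|-|1-v|-|1-w|$. The three marginals of the measure defining $\Lambda$, including the weight $\kappa$, are bounded above by $\P^+$, $\P^-$, and $\P^+$. So \eqref{kappa} and Lemma~\ref{models} give $\lambda_0\ge1-O(\sqrt\epsilon)$. It follows that $\lambda_{J+1}\ge\frac12$ when $\epsilon$ is small and $n$ is large.

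Only progressions in $A$ contribute to $\lambda_{J+1}$. A trivial progression has $V=S$. Since $d\P^+/d\P\le5/\beta$ and $t\ge\frac58$, this event has probability at most $5\beta^{-1}(7/8)^n$. Trivial progressions thus contribute at most $5\beta^{-1}K_{J+1}^3(7/8)^n<\frac12$. So $A$ contains a non-trivial progression, and the proposition holds with $c_0=\epsilon$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Concluding remarks and conjectures}

\subsection*{The correct bounds}
In view of \eqref{sphere}, the natural goal is a genuine power saving. We have not been able to prove one.

\begin{conjecture}
There is $c>0$ such that $r(N,d)\ll d^{-c}$ for all $N\ge3$.
\end{conjecture}

The factor $\log\log d$ enters twice. Passing to a subcube costs a power of $\log n$ in the dimension, even when the gain is bounded. The proof of Lemma~\ref{models} also takes a union bound over about $\log\log n$ scales. Removing the first loss seems to require a version of Theorem~\ref{inverse} relative to the characters already found, so that coordinates need not be merged at every step.

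\subsection*{Limits of the method}
Lemma~\ref{merge} uses generators with entries of both signs, so it does not produce combinatorial lines. This cannot be avoided: there are subsets of $\{1,2,3\}^d$ of density $\exp(-O(\sqrt{\log d}))$ with no combinatorial line \cite{Po10}. Theorem~\ref{main} therefore shows that the extremal sets in Moser's problem are much sparser than those in the density Hales--Jewett theorem.

The gap between Raghavan's exponent $1/6$ and Behrend's exponent $1/2$ for $r(N,1)$ is not narrowed here, because the argument needs the dimension to be large compared with the reciprocal of the density.

\end{document}
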